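\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\oa}{{\bar 0}}
\newcommand{\ob}{{\bar 1}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zo}{\mathcal Z}
\newcommand{\nb}{\bar{\mathfrak n}}
\newcommand{\pb}{\bar{\mathfrak p}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\pf}{pf}
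\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A Langlands classification for Lie supergroups]{A Langlands classification for real reductive Lie supergroups and the irreducible representations of $D(2,1;\alpha)$, $G(3)$ and $F(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Langlands classification for real reductive Lie supergroups, with no assumption on the central character. We also give the criterion, in terms of the Langlands data, for an irreducible representation to carry an invariant superhermitian form. For $D(2,1;\alpha)$, $G(3)$, $F(4)$ and $\mf{osp}(m|2)$ we go further and parametrise all simple supermodules by simple modules of the even part, subject to one explicit Pfaffian condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of the unitary dual of a real reductive Lie group starts from two theorems. Langlands \cite{La} describes all irreducible admissible representations in terms of tempered representations of Levi subgroups. Knapp and Zuckerman \cite{KZ} determine which of them carry an invariant Hermitian form. Positivity of the form is examined only afterwards.

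For Lie supergroups positivity \cite{CCTV} is so restrictive that many simple supergroups have no non-trivial unitary representation \cite{NS}. De Goursac and Michel \cite{dGM} therefore work with indefinite superhermitian forms. Minimal representations with such a form were constructed for $\mf{osp}(p,q|2n)$ in \cite{BF} and for $D(2,1;\alpha)$ in \cite{BC1,BC2}, partly as test cases for the right notion of unitarity. The class from which these examples are drawn has remained undescribed: to our knowledge, neither of the two classical theorems has been extended to supergroups.

Several partial results are known. By Alldridge \cite{Al}, the problem is equivalent to one about Harish-Chandra supermodules. Generic and strongly typical central characters reduce to the even part, by Penkov \cite{Pe} and Gorelik \cite{Go}. For superalgebras of type I, Chen and Mazorchuk \cite{CM} give a bijection between simple supermodules and simple supermodules of the even part. Chen, Coulembier and Mazorchuk \cite{CCM} obtain a weaker reduction when the even part has type $A$, which includes $D(2,1;\alpha)$. These results do not cover the atypical representations of $G(3)$, $F(4)$ and the general $\mf{osp}(m|2n)$.

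In this paper we prove both classical theorems for real reductive Lie supergroups. The difficulty is that a representation induced with parameter $\nu$ has many exponents over the underlying Lie group, which differ by sums of odd roots. They can lie in several Weyl chambers, and the largest one need not reveal $\nu$. However, they always lie in $\nu+\Zo$, up to the Weyl group, where $\Zo$ is a zonotope spanned by the odd roots. We show that the right parameter of an irreducible representation is \emph{the vector from $\Zo$ to the exponent farthest from $\Zo$}. Nearest point projections were used in the classification theory of Lie groups by Carmona \cite{Ca} and by Salamanca-Riba and Vogan \cite{SV}. Zonotopes of weights play a similar role in invariant theory \cite{SB}.

As in Langlands' theorem, the tempered representations are an input of this classification. For the three exceptional superalgebras and for $\mf{osp}(m|2)$ we prove a second theorem which needs no such input: it lists all simple supermodules in terms of the even part. Its proof compares modules with category $\mc O$ through the projective functors of \cite{BG}, an idea also used in \cite{CCM}. We do not list the tempered representations of the general $\mf{osp}(m|2n)$, and we do not discuss completions to Hilbert superspaces.

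\subsection{Contents}
Section \ref{S2} introduces the supergroups, the zonotope $\Zo$ and parabolic induction. Section \ref{S3} contains the growth estimates for the underlying Lie group. In Section \ref{S4} we prove the Langlands classification (Theorem \ref{ThL}) and the criterion for superhermitian forms (Theorem \ref{ThH}). In Section \ref{S5} we classify the simple supermodules of the exceptional superalgebras (Theorem \ref{ThE}) and deduce the admissible duals of their real forms (Corollary \ref{CorE}). We end with the list for $D(2,1;\alpha)$ and locate the Fock model of \cite{BC1} in it.

\subsection{Notations}
All modules are complex and morphisms of supermodules are even. We write $\Pi$ for the parity change. For a compact convex subset $C$ of a Euclidean space, $h_C(H)=\max_{x\in C}\ip{x,H}$ is its support function and $p_C$ is the nearest point projection onto $C$. If $\nu=\mu-p_C(\mu)$, then $\ip{p_C(\mu),\nu}=h_C(\nu)$.

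\section{Real reductive Lie supergroups}\label{S2}

\subsection{Definition}
Let $G=(G_0,\g)$ be a real Lie supergroup with $G_0$ in the Harish-Chandra class. Fix a Cartan involution, with maximal compact subgroup $K$. In its $(-1)$-eigenspace fix a $K$-invariant inner product and a maximal abelian subspace $\mf a$, and identify $\mf a$ with $\mf a^*$. Let $\Delta_\oa$ be the system of restricted roots of $\g_\oa$ and $W$ its Weyl group.

\begin{Def}
The supergroup $G$ is \textbf{real reductive} if $\mf a$ acts diagonalisably on $\g_\ob$ with real weights, and the multiset $\Delta_\ob$ of these weights satisfies $\Delta_\ob=-\Delta_\ob$.
\end{Def}

This covers the connected algebraic real forms, and their finite covers, of all basic classical and queer supergroups. It also covers the corresponding complex supergroups viewed as real ones.

A \textbf{Harish-Chandra supermodule} is a $(\g,K)$-supermodule $V$ which has finite length over $(\g_\oa,K)$. A sesquilinear form is \textbf{invariant} if it is $K$-invariant and
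\[
\ip{yv,w}=-(-1)^{|y||v|}\ip{v,yw}\qquad\text{for all }y\in\g.
\]
It is \textbf{superhermitian} if $\ip{v,w}=(-1)^{|v||w|}\overline{\ip{w,v}}$. The $K$-finite conjugate dual of $V$ is denoted by $V^\dagger$.

For $H\in\mf a$ let $\mf n_H$, $\mf l_H$ and $\nb_H$ be the sums of the positive, zero and negative eigenspaces of $\ad H$ in $\g$, and put $\pb_H=\mf l_H\oplus\nb_H$. Let $L_{H,0}$ and $K_H$ be the centralisers of $H$ in $G_0$ and $K$. Then $L_H=(L_{H,0},\mf l_H)$ is real reductive, with the same $\mf a$. Objects formed for a Levi subsupergroup $L$ get an index $L$.

Let $\rho_{0,H}$ and $\rho_{1,H}$ be the half sums of the weights of $\mf n_{H,\oa}$ and $\mf n_{H,\ob}$. They define positive characters $e^{\rho_{0,H}}$ and $e^{\rho_{1,H}}$ of $L_{H,0}$. Their difference $\rho_H=\rho_{0,H}-\rho_{1,H}$ is half a supertrace, so $e^{\rho_H}$ is a character of the supergroup $L_H$. We have $\rho_{-H}=-\rho_H$.

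\subsection{The odd zonotope}
\begin{Def}
The \textbf{odd zonotope} of $G$ is the Minkowski sum
\[
\Zo=\sum_{\beta\in\Delta_\ob}\left[-\tfrac14\beta,\tfrac14\beta\right]\subset\mf a .
\]
\end{Def}

It is convex and invariant under $W$ and $-1$. For $L=L_H$ the symmetry of $\Delta_\ob$ gives
\begin{equation}\label{EqZ}
\Zo=\Zo_L+\sum_{\ip{\beta,H}>0}\left[-\tfrac12\beta,\tfrac12\beta\right],\qquad \Zo_L\perp H.
\end{equation}
Hence $h_\Zo(H)=\ip{\rho_{1,H},H}$, and this maximum is attained exactly on the face $\rho_{1,H}+\Zo_L$.

\begin{lemma}\label{LemRefl}
Let $C\subset\mf a$ be compact, convex and $W$-invariant. Let $z\in C$ satisfy $\ip{z,\nu}=h_C(\nu)$. If $\alpha\in\Delta_\oa$ and $\ip{\alpha,\nu}>0$, then $\ip{\alpha,\nu+z}>0$.
\end{lemma}
\begin{proof}
Since $s_\alpha z\in C$, we have $\ip{z-s_\alpha z,\nu}\ge0$. Thus $\ip{\alpha,z}\ge 0$.
\end{proof}

\subsection{Parabolic induction}
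For a Harish-Chandra supermodule $\sigma$ of $L_H$, let $\nb_H$ act trivially on $\sigma\otimes e^{-\rho_H}$ and set
\[
\Ind_H\sigma=\Gamma\left(\Hom_{U(\pb_H)}(U(\g),\sigma\otimes e^{-\rho_H})_{K_H\text{-finite}}\right).
\]
Here homomorphisms of both parities are included, and $\Gamma$ is the Zuckerman functor from $K_H$ to $K$, in degree zero. By construction we have Frobenius reciprocity: composition with the evaluation map gives
\[
\Hom_{\g,K}(V,\Ind_H\sigma)=\Hom_{\mf l_H,K_H}(V/\nb_HV,\sigma\otimes e^{-\rho_H}).
\]
The same construction for $G_0$ is ordinary normalised parabolic induction \cite[Section XI.2]{KV}. We denote it by $\ind_H$. We write $\sigma^+$ for the $L_{H,0}$-module $\sigma\otimes e^{\rho_{1,H}}$.

\begin{lemma}\label{LemFilt}
Over $G_0$, the module $\Ind_H\sigma$ has a finite filtration. Its top quotient is $\ind_H\sigma^+$, through which evaluation factors. Its other factors are of the form $\ind_H(\sigma^+\otimes F)$, with $F$ an $L_{H,0}$-subquotient of $\bigwedge^j\mf n_{H,\ob}^*$ for some $j>0$.
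\end{lemma}
\begin{proof}
Omit the index $H$, and filter $U(\g)$ by the subspaces $U(\pb)\g_\ob^{\le j}U(\g_\oa)$. By the Poincar\'e-Birkhoff-Witt theorem, the argument of $\Gamma$ gets a filtration whose factors are the $K_H$-finite parts of
\[
\Hom_{U(\pb_\oa)}\left(U(\g_\oa),\textstyle\bigwedge^j(\g_\ob/\pb_\ob)^*\otimes\sigma^+\otimes e^{-\rho_0}\right).
\]
These are injective $(\mf k,K_H)$-modules, because $\g_\oa=\mf k+\pb_\oa$. So $\Gamma$ preserves the filtration. Finally, refine it by a filtration of $\bigwedge^j(\g_\ob/\pb_\ob)^*$ on whose factors $\nb_\oa$ acts trivially.
\end{proof}

\section{Growth of representations of $G_0$}\label{S3}

In this section $X$ is a Harish-Chandra module of $G_0$. We set
\[
r_HX=(X/\nb_{H,\oa}X)\otimes e^{\rho_{0,H}}.
\]
Let $b_X(H)$ be the largest real part of an eigenvalue of $H$ on $r_HX$. Let $R^t_HX\subset r_HX$ be the sum of the generalised eigenspaces with real part $t$.

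\subsection{Known results}
We use the following four facts.

\smallskip
\noindent\textbf{(A)} \cite{La}, \cite[Chapter IV]{BW}. For $\mu\in\mf a$ and an irreducible tempered representation $\delta$ of $L_{\mu,0}$, the module $I_0(\mu,\delta)=\ind_\mu(\delta\otimes e^\mu)$ has a unique irreducible submodule $J_0(\mu,\delta)$. Every irreducible Harish-Chandra module arises in this way, from a pair which is unique up to $N_K(\mf a)$. Moreover $J_0(\mu,\delta)^\dagger\cong J_0(-\mu,\delta)$.

\smallskip
\noindent\textbf{(B)} \cite[Section 2]{HS}. The spaces $H_p(\nb_{H,\oa},X)\otimes e^{\rho_{0,H}}$ are Harish-Chandra modules of $L_{H,0}$. For $p>0$ the eigenvalues of $H$ on them have real part smaller than $b_X(H)$. By the long exact sequence, $b_X(H)$ is therefore the maximum of its values on the composition factors of $X$, and $R^t_H$ is exact on modules with $b_X(H)\le t$.

\smallskip
\noindent\textbf{(C)} \cite[Theorem 3.6]{HS}. Let $D$ denote the Weyl discriminant and let $l\in L_{H,0}$ be regular. For large $s$, the following identity of characters holds at $l\exp(sH)$:
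\[
|D_{G_0}|^{1/2}\ch X=|D_{L_{H,0}}|^{1/2}\sum_p(-1)^p\ch\left(H_p(\nb_{H,\oa},X)\otimes e^{\rho_{0,H}}\right).
\]

\smallskip
\noindent\textbf{(D)} \cite[Section 6]{HS}. Put $t=b_X(H)$. For $v\in X$ and $v'\in X^\dagger$ we have
\[
e^{s\ip{\rho_{0,H},H}}\ip{\exp(sH)v,v'}=q_{v,v'}(s)+o(e^{st})\qquad(s\to\infty),
\]
where $q_{v,v'}$ is a uniquely determined finite sum of polynomials times exponentials $e^{\lambda s}$ with $\re\lambda=t$. The expansion may be differentiated in $s$. Since leading homology exponents are leading asymptotic exponents, not all $q_{v,v'}$ vanish.

\subsection{Estimates}
\begin{Def}
The set of \textbf{exponents} $\Lambda(X)\subset\mf a$ consists of all $\mu$ such that some $J_0(\mu,\delta)$ is a composition factor of $X$. It is finite and $W$-invariant.
\end{Def}

We say that $\mu$ is \textbf{$H$-positive} if $\ip{\alpha,\mu}>0$ for all $\alpha\in\Delta_\oa$ with $\ip{\alpha,H}>0$. In that case $L_{\mu,0}\subset L_{H,0}$, and induction in stages gives $I_0(\mu,\delta)=\ind_HI_0^L(\mu,\delta)$ for $L=L_H$. The next lemma follows the method of \cite{HS}.

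\begin{lemma}\label{LemChar}
Let $X$ be induced from $\delta\otimes e^\mu$ on any parabolic subgroup whose Levi factor $M$ contains $\exp\mf a$. Here $\delta$ is irreducible tempered and $\mu\in\mf a$ is central in $M$. Then $b_X(H)\le\max_{w\in W}\ip{w\mu,H}$.

If $X=I_0(\mu,\delta)$ and $\mu$ is $H$-positive, this maximum is $t=\ip{\mu,H}$, and evaluation gives $R_H^tX\cong I_0^L(\mu,\delta)$.
\end{lemma}
\begin{proof}
Let $l\in L_{H,0}$ be regular in $G_0$, with Cartan subalgebra $\mf t\ni H$, and put $g=l\exp(sH)$ for large $s$. The induced character formula \cite[Section 5]{HS} reads
\[
(|D_{G_0}|^{1/2}\ch X)(g)=\sum_x\left(|D_M|^{1/2}\,e^\mu\ch\delta\right)(xgx^{-1}).
\]
Here $x$ runs over the finite set $M\backslash\{x\in G_0:\Ad(x)\mf t\subset\mf m\}$. We can choose representatives with $\Ad(x)H\in\mf a$, so that $\Ad(x)H\in WH$. As $\delta$ is tempered, the term of $x$ is bounded by a polynomial in $s$ times $e^{s\ip{\mu,\Ad(x)H}}$.

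By (C), the same expression is a finite sum of exponentials in $s$. By (B), the terms of largest real part come from the character of $R_H^{b_X(H)}X$, so they are non-zero for some $l$. This proves the inequality.

If $\mu$ is $H$-positive, then $\mu$ and $H$ lie in a common closed chamber and the stabiliser of $\mu$ fixes $H$. So $\ip{\mu,wH}<t$ unless $wH=H$. The leading terms are thus those with $x\in L_{H,0}$, and they add up to the character formula for $I_0^L(\mu,\delta)$. The surjection $R^t_HX\to I_0^L(\mu,\delta)$ is therefore a map between modules with the same character, hence bijective.
\end{proof}

\begin{Prop}\label{PropEst}
Let $C\subset\mf a$ be compact, convex and $W$-invariant.
\begin{enumerate}
\item If $\mu\in\Lambda(X)$ and $\nu=\mu-p_C(\mu)$, then $b_X(\nu)\ge h_C(\nu)+|\nu|^2$.
\item We have $\Lambda(X)\subset C$ if and only if $b_X\le h_C$ on $\mf a$.
\item Let $F$ be a finite-dimensional representation whose set of $\mf a$-weights is $S\subset\mf a$. If $\Lambda(X)\subset C$, then $\Lambda(X\otimes F)\subset C+\conv S$.
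\item For a Harish-Chandra module $\tau$ of $L_{H,0}$ we have $\Lambda(\ind_H\tau)\subset\conv(W\Lambda_L(\tau))$.
\item If every $\mu\in\Lambda_L(\tau)$ is $H$-positive with $\ip{\mu,H}=t$, then $b_{\ind_H\tau}(H)\le t$ and evaluation gives $R^t_H\ind_H\tau\cong\tau$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Lemma \ref{LemRefl}, the element $\mu$ in (1) is $\nu$-positive. So Frobenius reciprocity gives a non-zero map $r_\nu J_0(\mu,\delta)\to I_0^L(\mu,\delta)$. On the target, $\nu$ acts with real part $\ip{\mu,\nu}=h_C(\nu)+|\nu|^2$. Now (1) follows from (B).

One implication of (2) follows from (1), the other from Lemma \ref{LemChar} and (B). For (3), filter $F$ by the eigenvalues of $H$. This gives $b_{X\otimes F}\le b_X+h_{\conv S}$, and we apply (2).

By (B), it suffices to prove (4) and (5) for an irreducible $\tau\subset I_0^L(\mu,\delta)$. Then $\ind_H\tau$ is a submodule of $\ind_HI_0^L(\mu,\delta)$, to which Lemma \ref{LemChar} applies. With (2) this gives (4). In (5), exactness of $R^t_H$ shows that evaluation is injective on $R^t_H\ind_H\tau$, and its image is $\tau$.
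\end{proof}

\section{The Langlands classification}\label{S4}

We return to the supergroup $G$. The invariants $\Lambda(V)$ and $b_V$ of a supermodule are those of its restriction to $G_0$. We write $d(V)$ for the largest distance from a point of $\Lambda(V)$ to $\Zo$.

\subsection{Tempered representations}
\begin{Def}
A Harish-Chandra supermodule $V$ is \textbf{tempered} if $\Lambda(V)\subset\Zo$. If $\nu\in\mf a$ is central in $\g$, then $V$ is \textbf{$\nu$-tempered} if $\Lambda(V)\subset\nu+\Zo$.
\end{Def}

By Proposition \ref{PropEst}(2) and (D), $V$ is tempered if and only if, for every $H\in\mf a$, its matrix coefficients at $\exp(sH)$ are bounded by a polynomial times $e^{-s\ip{\rho_H,H}}$. This is Harish-Chandra's condition, with the roots counted by superdimension. The $\nu$-tempered representations are those which are tempered modulo the centre. They need not be twists of tempered ones, since the centre may lie in $[\g,\g]$, as it does for $\mf{gl}(1|1)$.

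\begin{Def}
A \textbf{Langlands datum} is a pair $(\nu,\sigma)$, where $\nu\in\mf a$ and $\sigma$ is an irreducible $\nu$-tempered Harish-Chandra supermodule of $L_\nu$. Its \textbf{standard module} is $I(\nu,\sigma)=\Ind_\nu\sigma$.
\end{Def}

For a given $\nu$ we abbreviate
\[
L=L_\nu,\qquad \rho_i=\rho_{i,\nu},\qquad t=h_\Zo(\nu)+|\nu|^2,\qquad R=R_\nu^t.
\]

\subsection{Standard modules}
\begin{Prop}\label{PropStd}
Let $I=I(\nu,\sigma)$ be a standard module.
\begin{enumerate}
\item We have $\Lambda(I)\subset\conv(W\nu)+\Zo$ and $b_I(\nu)\le t$. Evaluation gives $RI\cong\sigma^+$.
\item Let $U\ne0$ be a subquotient of $I$. If $RU=0$, then $d(U)<|\nu|$. If $RU\neq0$, then $d(U)=|\nu|$, and $\mu-p_\Zo(\mu)\in W\nu$ for every $\mu\in\Lambda(U)$ at distance $d(U)$ from $\Zo$.
\end{enumerate}
\end{Prop}
\begin{proof}
Consider a factor $\ind_\nu(\sigma^+\otimes F)$ in Lemma \ref{LemFilt}, allowing $j=0$. The set $S$ of weights of $F$ consists of negatives of sums of $j$ distinct members of the multiset of weights of $\mf n_{\nu,\ob}$. Proposition \ref{PropEst}(3) for $L_{\nu,0}$ and equation \eqref{EqZ} give
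\[
\Lambda_L(\sigma^+\otimes F)\subset\nu+\rho_1+\Zo_L+\conv S\subset\nu+\Zo .
\]
The claim about $\Lambda(I)$ follows from Proposition \ref{PropEst}(4).

For $z\in\Zo$ and $w\in W$ we have $\ip{w(\nu+z),\nu}\le t$. Equality forces $w\nu=\nu$ and $\ip{z,\nu}=h_\Zo(\nu)$. If $j>0$, every $z\in\rho_1+\Zo_L+\conv S$ has $\ip{z,\nu}<h_\Zo(\nu)$. So the factors with $j>0$ have $b(\nu)<t$, by Proposition \ref{PropEst}(4) and (2).

If $j=0$, the exponents are of the form $\nu+z$ with $z$ in the face $\rho_1+\Zo_L$. They pair with $\nu$ to $t$, and they are $\nu$-positive by Lemma \ref{LemRefl}. Proposition \ref{PropEst}(5) and the exactness of $R$ now finish the proof of (1).

By (1), each $\mu\in\Lambda(U)$ is a sum $x+z$ with $x\in\conv(W\nu)$ and $z\in\Zo$. Its distance to $\Zo$ is at most $|x|\le|\nu|$. If it equals $|\nu|$, then $x\in W\nu$ and $z=p_\Zo(\mu)$. In that case we may assume $x=\nu$, and Proposition \ref{PropEst}(1) gives $RU\ne0$. Conversely, apply Proposition \ref{PropEst}(2) to the closed $d(U)$-neighbourhood of $\Zo$. It gives $b_U(\nu)\le h_\Zo(\nu)+d(U)|\nu|$, so $RU\neq0$ implies $d(U)\ge|\nu|$.
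\end{proof}

\begin{Prop}\label{PropEmb}
Every irreducible Harish-Chandra supermodule $V$ embeds in a standard module.
\end{Prop}
\begin{proof}
Choose $\mu\in\Lambda(V)$ at maximal distance from $\Zo$ and put $\nu=\mu-p_\Zo(\mu)$. If $\nu=0$, then $V=I(0,V)$, so assume $\nu\neq0$. By Proposition \ref{PropEst}(2),
\begin{equation}\label{EqB}
b_V(H)\le h_\Zo(H)+|\nu||H|\qquad\text{for all }H\in\mf a.
\end{equation}
By Proposition \ref{PropEst}(1), equality holds at $H=\nu$. Hence $E=RV$ is non-zero.

We first show that $E\otimes e^{-\rho_0}$ is a module over the supergroup $L$. The action map $\nb_{\nu,\ob}\otimes V\to V$ is $\pb_{\nu,\oa}$-equivariant, so it induces a map of normalised $\nb_{\nu,\oa}$-coinvariants. On the source, the eigenvalues of $\nu$ have real part smaller than $t$, because those on $\nb_{\nu,\ob}$ are negative. So the image of $\nb_{\nu,\ob}V$ in $r_\nu V$ has no component in $E$. Therefore $E\otimes e^{-\rho_0}$ is a sum of generalised eigenspaces of $\nu$ in $V/\nb_\nu V$. Since $\nu$ is central in $\mf l_\nu$, it is a direct summand over $(\mf l_\nu,K_\nu)$.

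Next we bound the exponents of $E$. Let $H'\in\mf a$ and let $\varepsilon>0$ be small. Then $\nb_{\nu+\varepsilon H'}=\nb_\nu\oplus(\nb_{H'}\cap\mf l_\nu)$, so $r^L_{H'}E$ is a direct summand of $r_{\nu+\varepsilon H'}V$. By \eqref{EqB} and \eqref{EqZ},
\begin{align*}
t+\varepsilon\, b_E(H')&\le h_\Zo(\nu+\varepsilon H')+|\nu||\nu+\varepsilon H'|\\
&=t+\varepsilon\left(\ip{\nu+\rho_1,H'}+h_{\Zo_L}(H')\right)+O(\varepsilon^2).
\end{align*}
Proposition \ref{PropEst}(2) for $L_{\nu,0}$ gives $\Lambda_L(E)\subset\nu+\rho_1+\Zo_L$.

Choose an irreducible quotient $\sigma\otimes e^{-\rho_\nu}$ of the supermodule $E\otimes e^{-\rho_0}$. Then $\sigma^+$ is a quotient of $E$, so $\sigma$ is $\nu$-tempered. Frobenius reciprocity gives a non-zero map $V\to I(\nu,\sigma)$.
\end{proof}

\subsection{The classification}
\begin{theorem}[Langlands classification]\label{ThL}
Let $G$ be a real reductive Lie supergroup.
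\begin{enumerate}
\item Every standard module $I(\nu,\sigma)$ has a unique irreducible submodule $J(\nu,\sigma)$.
\item The map $(\nu,\sigma)\mapsto J(\nu,\sigma)$ is a bijection from $N_K(\mf a)$-conjugacy classes of Langlands data to isomorphism classes of irreducible Harish-Chandra supermodules.
\item Up to $W$, the parameter of an irreducible $V$ is $\nu=\mu-p_\Zo(\mu)$, for any exponent $\mu$ of $V$ at maximal distance from $\Zo$. The module $\sigma$ is the summand of $(V/\nb_\nu V)\otimes e^{\rho_\nu}$ on which $\nu$ acts with real part $|\nu|^2$.
\item All composition factors of $I(\nu,\sigma)/J(\nu,\sigma)$ are of the form $J(\nu',\sigma')$ with $|\nu'|<|\nu|$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $U$ be a non-zero submodule of $I=I(\nu,\sigma)$. By Frobenius reciprocity evaluation is non-zero on $U$, hence surjective, since $\sigma$ is irreducible. By Proposition \ref{PropStd}(1) and the exactness of $R$ we get $RU=RI\cong\sigma^+$ and $R(I/U)=0$. So no non-zero submodule of $I$ embeds in $I/U$. Any two non-zero submodules therefore intersect, which proves (1).

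For $V=J(\nu,\sigma)$ the first claim of (3) is Proposition \ref{PropStd}(2). The summand in the second claim is a quotient of $RV\otimes e^{-\rho_1}$, and evaluation maps it $L$-equivariantly onto $\sigma$. The composite is bijective, so the summand is isomorphic to $\sigma$. Thus the map in (2) is injective. It is surjective by Proposition \ref{PropEmb}. Finally (4) follows from $R(I/V)=0$ and Proposition \ref{PropStd}(2), since $d(J(\nu',\sigma'))=|\nu'|$.
\end{proof}

The same method reduces tempered representations one step further. Call an irreducible tempered $V$ \textbf{discrete} if $b_V(H)<h_\Zo(H)$ for all $H\in\mf a$ which are not central in $\g$. For a Lie group this is square integrability modulo the centre.

\begin{Cor}
Every irreducible tempered supermodule $V$ embeds in $\Ind_H\sigma$ for some $H\in\mf a$ and some discrete representation $\sigma$ of $L_H$.
\end{Cor}
\begin{proof}
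Among all $H$ with $b_V(H)=h_\Zo(H)$, which include $H=0$, choose one with $\dim\mf l_H$ minimal. Repeat the proof of Proposition \ref{PropEmb} with $E=R_H^{h_\Zo(H)}V$, using $b_V\le h_\Zo$ in place of \eqref{EqB}. This gives
\[
b_E(H')\le\ip{\rho_{1,H},H'}+h_{\Zo_L}(H'),
\]
now without an error term. If $H'$ is not central in $\mf l_H$, then $\mf l_{H+\varepsilon H'}$ is smaller than $\mf l_H$, so the inequality is strict.
\end{proof}

\subsection{Superhermitian forms}
\begin{theorem}[Superhermitian dual]\label{ThH}
We have $J(\nu,\sigma)^\dagger\cong J(-\nu,\sigma^\dagger)$. The module $J(\nu,\sigma)$ has a non-degenerate invariant superhermitian form of parity $\epsilon\in\{0,1\}$ if and only if there is a $w\in N_K(\mf a)$ with
\[
w\nu=-\nu\qquad\text{and}\qquad w\sigma\cong\Pi^\epsilon\sigma^\dagger .
\]
The form is then unique up to a real scalar.
\end{theorem}
\begin{proof}
By (A) and $\Zo_L=-\Zo_L$, the pair $(-\nu,\sigma^\dagger)$ is a Langlands datum. Put $V=J(\nu,\sigma)$, apply (D) with $H=\nu$, and define $\phi(v,v')=q_{v,v'}(0)$ on $V\times V^\dagger$. Differentiating the expansion gives
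\begin{equation}\label{EqDer}
q^{(k)}_{v,v'}(0)=\phi\left((\nu+\ip{\rho_0,\nu})^kv,v'\right).
\end{equation}
In particular $\phi\ne0$.

Let $y\in\g$ be homogeneous with $[\nu,y]=ay$. The action $\g\otimes V\to V$ is a $(\g_\oa,K)$-morphism, so
\[
\ip{\exp(s\nu)yv,v'}=-(-1)^{|y||v|}e^{as}\ip{\exp(s\nu)v,yv'}.
\]
Compare the expansions of both sides. For $a<0$ we get $\phi(\nb_\nu V,V^\dagger)=0$. For $a>0$ we get $\phi(V,\mf n_\nu V^\dagger)=0$. For $a=0$ we see that $\phi$ is $\mf l_\nu$-invariant, and it is clearly $K_\nu$-invariant.

By \eqref{EqDer}, $\phi$ vanishes on the generalised eigenspaces of $\nu+\ip{\rho_0,\nu}$ in $V/\nb_\nu V$ whose real part is not $t$. By Theorem \ref{ThL}(3) it is thus a non-zero invariant pairing between $\sigma\otimes e^{-\rho_\nu}$ and $V^\dagger/\nb_{-\nu}V^\dagger$. Since $\rho_\nu=-\rho_{-\nu}$, Frobenius reciprocity embeds $V^\dagger$ in $I(-\nu,\sigma^\dagger)$. This proves the first claim.

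A non-zero invariant sesquilinear form of parity $\epsilon$ exists if and only if $V\cong\Pi^\epsilon V^\dagger$. By Theorem \ref{ThL}(2) this is the stated condition. By Schur's lemma these forms then make up a complex line. The antilinear involution $\psi(v,w)\mapsto(-1)^{|v||w|}\overline{\psi(w,v)}$ preserves this line, and its fixed points are the superhermitian forms.
\end{proof}

\section{The exceptional Lie superalgebras}\label{S5}

In this section $\g$ is a finite-dimensional complex Lie superalgebra with $\g_\oa=\mf s\oplus\mf r$, a sum of ideals with $\mf s=\langle e,h,f\rangle\cong\mf{sl}(2)$. We assume that $\g_\ob$ is a sum of $m$ copies of the two-dimensional $\mf s$-module. The main examples are
\[
\begin{array}{c|cccc}
\g& D(2,1;\alpha)&G(3)&F(4)&\mf{osp}(m|2)\\ \hline
\mf r&\mf{sl}(2)\oplus\mf{sl}(2)&G_2&\mf{so}(7)&\mf{so}(m)\\
m&4&7&8&m
\end{array}
\]
We classify all simple $\g$-supermodules, without any finiteness assumption. A module is \textbf{$\mf s$-finite} if $\mf s$ acts locally finitely on it. The $\mf s$-finite vectors of a $\g$-supermodule form a submodule.

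\subsection{Highest weight modules and Pfaffians}
Let $\g(j)$ be the $j$-eigenspace of $\ad h$, so $\g(0)=\C h\oplus\mf r$. Let $A$ be an auxiliary associative algebra and $N$ a $U(\mf r)\otimes A$-module of fixed parity. For $c\in\C$, let $h$ act on $N$ by $c-1$ and $\g(>0)$ by zero, and form $U(\g)\otimes_{U(\g(\ge0))}N$. If $N$ is simple, this $U(\g)\otimes A$-module has a unique simple quotient $L(c,N)$. Every simple $U(\g)\otimes A$-supermodule on which $h$ is diagonalisable with eigenvalues bounded above is of this form, for a unique pair $(c,N)$.

\begin{Def}
Let $c$ be a positive integer, take $N=U(\mf r)$ and put $v=1\otimes1$. For $x_1,\dots,x_{2c}\in\g(1)$ define $\pf(x_1,\dots,x_{2c})\in U(\mf r)$ by
\[
x_1\cdots x_{2c}f^cv=\pf(x_1,\dots,x_{2c})v .
\]
The span $\Pf_c\subset U(\mf r)$ of these elements is the space of \textbf{Pfaffians} of order $c$.
\end{Def}

Since $e$ is central in $\g(>0)$ and $ef^cv=0$, the map $\pf$ is alternating. In particular $\Pf_c=0$ for $2c>m$.

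\begin{lemma}\label{LemPf}
The module $L(c,N)$ is $\mf s$-finite if and only if $c$ is a positive integer and $\Pf_cN=0$. Otherwise $f$ acts injectively on it.
\end{lemma}
\begin{proof}
The submodule of $\mf s$-finite vectors contains $\ker f$, which gives the last claim. This submodule is non-zero if and only if it contains $N$, that is, if $c$ is a positive integer and $f^cN=0$ in $L(c,N)$. The latter means that the elements of degree $2c$ in $U(\g(>0))$ annihilate $f^cN$ in the induced module. As $ef^cN=0$, this is the condition $\Pf_cN=0$.
\end{proof}

\subsection{Reduction to highest weight modules}
Put $\Omega=(h+1)^2+4fe$. It acts by $c^2$ on the Verma module $\Delta(c)$ of $\mf s$ with highest weight $c-1$. For an integer $k\ge1$ let $P(k)$ be the projective cover of $\Delta(-k)$ in category $\mc O$. On $P(k)$ the operator $\Omega-k^2$ is non-zero and has square zero. The set
\[
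\Sigma=\{0<\re z<1\}\cup\{\re z\in\{0,1\},\ \operatorname{Im}z\ge0\}
\]
is a fundamental domain for the maps $z\mapsto\pm z+2n$, $n\in\Z$.

Fix $\gamma\in\Sigma\setminus\{1\}$ and put $B=U(\mf s)/(\Omega-\gamma^2)$ and $\Delta=\Delta(\gamma)$, both purely even. The module $\Delta$ is simple and projective in $\mc O$. From now on $F$ denotes a finite-dimensional $\mf s$-module, in which the parity of a weight vector is that of its weight.

By \cite[Theorem 3.5]{BG}, the functor $-\otimes_B\Delta$ is fully faithful on direct summands of the $(U(\mf s),B)$-bimodules $F\otimes B$. Decomposing $F\otimes\Delta$, we find that $F\otimes B$ is a direct sum of bimodules $\Theta_c$, $c\in\gamma+\Z$. Here $\Theta_\gamma=B$, the parity of $\Theta_c$ is that of $c-\gamma$, and
\[
\Theta_c\otimes_B\Delta=\begin{cases}P(|c|)&\text{if }\gamma=0\text{ and }c\neq0,\\ \Delta(c)&\text{otherwise.}\end{cases}
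\]
The only even $\Theta_c$ with $c^2=\gamma^2$ is $B$. So for every even $B$-module $X$:
\begin{equation}\label{EqKey}
\begin{gathered}
\text{the generalised $\gamma^2$-eigenspace of $\Omega$ in $(F\otimes X)_\oa$}\\
\text{is }\Hom_{\mathrm{bimod}}(B,F\otimes B)\otimes X.
\end{gathered}
\end{equation}

The functors $T_c=\Hom_{\mf s}(\Theta_c,-)$ are the usual translation functors. Consider them on modules of parity $c-\gamma$ on which $\Omega=c^2$. For $\gamma\ne0$ they are equivalences onto $B$-modules \cite[Theorem 4.1]{BG}. For $\gamma=0$ they are translations to the wall, which annihilate only the $\mf s$-finite modules.

Put $X_F=U(\g)\otimes_{U(\mf s)}(F\otimes B)$. As a $(U(\mf s),B)$-bimodule it is isomorphic to $S(\mf r\oplus\g_\ob)\otimes F\otimes B$, so it is a direct sum of copies of the $\Theta_c$.

\begin{lemma}\label{LemType}
Let $V$ be a simple $\g$-supermodule which is not $\mf s$-finite. Then $V$ is a quotient of some $X_F$ for some $\gamma\in\Sigma\setminus\{1\}$, or $\Pi V$ is such a quotient for $\gamma=0$.
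\end{lemma}
\begin{proof}
Since $V$ is finitely generated over $\g_\oa$, it has a simple $\g_\oa$-quotient $M$. So $V$ embeds in the coinduced module, which is $\bigwedge\g_\ob^*\otimes M$ over $\g_\oa$. By Dixmier's lemma $\Omega$ is a scalar on $M$. Hence $\Omega$ satisfies a polynomial equation on $V$, and it has an eigenvector of some parity $\epsilon$. Write the eigenvalue as $c^2$, with $c+\epsilon\in\gamma+2\Z$ and $\gamma\in\Sigma$. If $\gamma=1$, replace $V$ by $\Pi V$ to get $\gamma=0$. The eigenspace is not $\mf s$-finite, so $T_cV\ne0$, and the claim follows.
\end{proof}

Consequently every simple $V$ has a \textbf{type} $\gamma\in\Sigma$, determined as follows: $V$ is the sum of the spaces
\[
V_c=\text{the generalised $c^2$-eigenspace of $\Omega$ in parity }c-\gamma,\qquad c\in\gamma+\Z.
\]
For $\mf s$-finite $V$ this is clear, because $V=L(c,N)$. The functor $\Pi$ exchanges the types $0$ and $1$, and for these types $V_c=V_{-c}$.

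\begin{Prop}\label{PropTr}
Let $\gamma\in\Sigma\setminus\{1\}$. There is a bijection $V\leftrightarrow Y$ between
\begin{itemize}
\item simple $\g$-supermodules $V$ of type $\gamma$ which are not $\mf s$-finite, and
\item modules $Y=L(c,N)$ which are not $\mf s$-finite, where $c\in\gamma+\Z$ and $N$ is a simple $U(\mf r)\otimes B$-module of parity $c-\gamma$.
\end{itemize}
For all $j\in\gamma+\Z$ we have $T_jV\cong\Hom_{\mf s}(\Theta_j\otimes_B\Delta,Y)$, compatibly with the actions of $\mf r$, $B$ and $\Omega$.
\end{Prop}
\begin{proof}
Let $\mc C$ be the category of $\g$-supermodules $V$ such that, for all $F$, the operator $\Omega$ is locally finite on $F\otimes V$ and is a scalar on its generalised $\gamma^2$-eigenspace in $(F\otimes V)_\oa$. This category is closed under subquotients and direct sums, and it contains all $X_F$ by \eqref{EqKey}. The space $\Hom_\g(X_F,V)$ is the $\gamma^2$-eigenspace in $(F^*\otimes V)_\oa$. So the $X_F$ are projective in $\mc C$.

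Let $\mc C'$ be the category of $U(\g)\otimes B$-supermodules on which $h$ is diagonalisable and $e$ is locally nilpotent. Put $Y_F=(X_F\otimes_B\Delta)\otimes B$, where $B$ acts on the last factor. Then $\Hom(Y_F,Y)=\Hom_{\mf s}(\Delta,F^*\otimes Y)$, so the $Y_F$ are projective in $\mc C'$.

Let $\Psi(F,F')$ be the space of $(U(\g),B)$-bimodule maps $X_F\to X_{F'}$. Apply \eqref{EqKey} to $F^*\otimes S(\mf r\oplus\g_\ob)\otimes F'$, once with $X=B$ and once with $X=\Delta$. This gives
\[
\Hom_{\mc C}(X_F,X_{F'})=\Psi(F,F')\otimes B^{\mathrm{op}}=\Hom_{\mc C'}(Y_F,Y_{F'}).
\]
On the left $\psi\otimes b$ acts by $x\mapsto\psi(x)b$. On the right it acts by $x\otimes u\otimes b'\mapsto\psi(x)\otimes u\otimes b'b$. Both identifications respect composition. So the $X_F$ and the $Y_F$ span isomorphic full subcategories.

For any family of finitely generated projective objects in a category such as $\mc C$ or $\mc C'$, the functor $V\mapsto\Hom(-,V)$ gives a bijection from their simple quotients to the simple modules over the full subcategory they span. We obtain a bijection between the simple quotients of the $X_F$ and those of the $Y_F$, with $\Hom(X_F,V)\cong\Hom(Y_F,Y)$. The actions of $\mf r$ and $\Omega$ on these spaces, and the projections onto the summands $\Theta_j$, come from $\Psi(F,F)$. This proves the formula for $T_jV$.

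The simple quotients of the $X_F$ are described by Lemma \ref{LemType}. None of them is $\mf s$-finite, since $\gamma^2$ is not the square of a positive integer. The eigenvalues of $h$ on $Y_F$ are bounded above, so its simple quotients are modules $L(c,N)$ with $c$ and $N$ as stated. They are not $\mf s$-finite for the same reason. Conversely, if $L(c,N)$ is not $\mf s$-finite, then it contains $\Delta(c)$ by Lemma \ref{LemPf}. It then receives a non-zero map from $\Theta_c\otimes_B\Delta$, so it is a quotient of some $Y_F$.
\end{proof}

The proposition also applies to $\g=\g_\oa$, where all $\Pf_c$ vanish. It then says that $T_c$ is a bijection from the simple $\g_\oa$-modules $M$ with $\Omega=c^2$ which are not $\mf s$-finite to the simple $U(\mf r)\otimes B$-modules. As $M$ is a quotient of $\Theta_c\otimes_BT_cM$, the modules $M$ and $T_cM$ have the same annihilator in $U(\mf r)$.

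\subsection{The classification}
\begin{Def}\label{DefLead}
The \textbf{leading term} $(c,M)$ of a simple $\g$-supermodule $V$ of type $\gamma$ is defined as follows.
\begin{enumerate}
\item If $\gamma\notin\Z$ or $V$ is $\mf s$-finite, then $c$ is the largest element of $\gamma+\Z$ with $V_c\ne0$, and $M=V_c$.
\item Otherwise, if $\Omega$ is diagonalisable on $V$, then $c$ is the largest integer $\le0$ with $V_c\ne0$, and $M=V_c$.
\item In the remaining case, $c$ is the largest integer with $(\Omega-c^2)V_c\ne0$, and $M=(\Omega-c^2)V_c$.
\end{enumerate}
\end{Def}

\begin{theorem}[Simple supermodules]\label{ThE}
Taking the leading term is a bijection from the isomorphism classes of simple $\g$-supermodules to the isomorphism classes of pairs $(c,M)$ with the following properties:
\begin{itemize}
\item $M$ is a simple $\g_\oa$-module, of parity $|M|\in\{0,1\}$, on which $\Omega=c^2$;
\item $c+|M|\in\Sigma+2\Z$;
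\item $M$ is $\mf s$-finite if and only if $c$ is a positive integer and $\Pf_cM=0$.
\end{itemize}
\end{theorem}

For $c\notin\Z$ the second condition only fixes the sign of $c$ and the third is empty. For $c\in\Z$ the second condition is empty.

\begin{proof}
By Lemma \ref{LemPf}, the $\mf s$-finite simple supermodules are the $L(c,N)$ with $c$ a positive integer and $N$ a simple $\mf r$-module killed by $\Pf_c$. The leading term of such a module is $(c,\C^c\otimes N)$, with $\C^c$ the simple $\mf s$-module of dimension $c$. This accounts exactly for the pairs with $\mf s$-finite $M$.

Now assume that $V$ is not $\mf s$-finite. Applying $\Pi$ if needed, we may assume $\gamma\ne1$. Let $Y=L(c,N)$ correspond to $V$. We claim that $V$ has leading term $(c,M)$, with $M$ simple and $T_cM\cong N$. The theorem follows from this claim, Lemma \ref{LemPf}, Proposition \ref{PropTr} and the paragraph after it.

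Each $V_j$ is the sum of the images of the maps in $T_jV$. So $V_j=0$ if and only if $T_jV=0$. Likewise $\Omega-j^2$ kills $V_j$ if and only if it kills $T_jV$.

If $\gamma\neq0$, then $T_jV=\Hom_{\mf s}(\Delta(j),Y)$. This is zero for $j>c$ and equals $N$ for $j=c$. So the leading term is $(c,V_c)$ and $T_cV_c\cong N$.

Let $\gamma=0$. For $k\ge0$ let $Y_k$ be the generalised $k^2$-eigenspace of $\Omega\in U(\g)$ in $Y$. Then $T_kV$ is the weight space $Y_k[-k-1]$. If $k>c$, then $Y_k$ has no vector of weight $k-1$. It is then a sum of copies of $\Delta(-k)$, so $\Omega$ is a scalar on $V_k$. It is always a scalar on $V_0$.

Suppose $c\le0$. Then $\Omega$ is diagonalisable on $V$. Also $T_kV=0$ for $0\le k<-c$, and $T_cV=N$. So the leading term is again $(c,V_c)$.

Suppose $c>0$ and put $x=\Omega-c^2$. Its square is zero on $V_c$ and on $Y_c$. On $Y_c[-c-1]$ we have
\[
4^cf^ce^c=\prod_{i=0}^{c-1}\left(\Omega-(c-2i)^2\right),
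\]
which is a non-zero multiple of $x$. Now $Y_c$ is a quotient of a sum of copies of $P(c)$, and in $P(c)$ the operator $e^c$ maps the weight space $-c-1$ onto the weight space $c-1$. Hence $e^cY_c[-c-1]=N$. As $f$ is injective on $Y$, we obtain $xT_cV\cong f^cN\cong N$. So we are in case (3) of Definition \ref{DefLead}, with $M=xV_c$. The functor $T_c$ is exact on $\mf s$-subquotients of $V$, so $T_cM=xT_cV\cong N$.

It remains to see that $M$ is simple in each case. A non-zero $\g_\oa$-submodule $M'\subset M$ is not $\mf s$-finite, since $V$ has no non-zero $\mf s$-finite vectors. So $T_cM'\ne0$, and $T_cM'=T_cM$ because $N$ is simple. But $M$ is a quotient of $V_c$, so it is the sum of the images of the maps in $T_cM$. Thus $M'=M$.
\end{proof}

\subsection{Real forms}
\begin{Cor}\label{CorE}
Let $G$ be a connected real form of one of the superalgebras in the table above. The irreducible Harish-Chandra supermodules of $G$ correspond bijectively to those pairs $(c,M)$ of Theorem \ref{ThE} in which $M$ is an irreducible Harish-Chandra module of $G_0$.

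Suppose that $\mf s$ is defined over $\R$ and $c$ is real. Then the supermodule has a non-degenerate even invariant superhermitian form if and only if $M$ has a non-degenerate invariant Hermitian form.
\end{Cor}
\begin{proof}
The module $M$ is a submodule of $V$, and $V$ is a quotient of $U(\g)\otimes_{U(\g_\oa)}M\cong\bigwedge\g_\ob\otimes M$. As $K$ is connected, this proves the first claim.

For the second, $\Omega$ is self-adjoint for the pairing of $V$ with $V^\dagger$, and its eigenvalues are real. So $(V^\dagger)_j=(V_j)^\dagger$, and the images of $\Omega-j^2$ on these two spaces are dual to each other. Also $V^\dagger$ is $\mf s$-finite if and only if $V$ is. Hence $V^\dagger$ has leading term $(c,M^\dagger)$, and $V\cong V^\dagger$ if and only if $M\cong M^\dagger$. We conclude as in Theorem \ref{ThH}.
\end{proof}

This proof also applies when $G_0$ is a covering group with infinite centre.

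\subsection{The superalgebra $D(2,1;\alpha)$}
Let $\alpha\notin\{0,-1\}$. We use the realisation $\Gamma(\frac{1+\alpha}2,-\frac12,-\frac\alpha2)$ from \cite[Section 2]{BC1}, take for $\mf s$ the first copy of $\mf{sl}(2)$, and write $\Omega_i$ for the Casimir element of the $i$-th copy. Since $m=4$, only $\Pf_1$ and $\Pf_2$ can be non-zero.

The element $\pf(x_1,x_2)$ is the $\mf r$-component of $[x_1,[x_2,f]]$, and these components span $\mf r$. The space $\Pf_2$ is spanned by one $\mf r$-invariant element of degree two. Its symbol is proportional to the Pfaffian of the $\mf r$-valued form $\pf(x_1,x_2)$, hence to the symbol of $\Omega_2-\alpha^2\Omega_3$.

To find the constant term, consider the polynomial module $\mc P(\C^{2|2})/\mc I_\alpha$ of \cite[Section 4]{BC1}, for $\alpha\neq1$. The eigenvalues of $h$ on it are $0$ and $\pm1$, so $\Pf_2$ kills the $1$-eigenspace. There $\Omega_2=\alpha^2$ and $\Omega_3=1$. So the constant term is zero, and by continuity this also holds for $\alpha=1$. Thus
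\[
\Pf_1=\mf r,\qquad \Pf_2=\C(\Omega_2-\alpha^2\Omega_3).
\]

\begin{Cor}
Let $\alpha$ be real and let $G_0$ be a connected covering group of $SL(2,\R)^3$. The irreducible Harish-Chandra supermodules of $D(2,1;\alpha)$ correspond bijectively to the following pairs $(c,M)$. The module $M=M_1\boxtimes M_2\boxtimes M_3$ is an irreducible Harish-Chandra module of $G_0$ with a parity, $\Omega_1=c^2$ on $M$, $c+|M|\in\Sigma+2\Z$, and
\begin{itemize}
\item for $c=-1,-2,\dots$, the module $M_1$ is infinite-dimensional;
\item for $c=1$, the module $M_1$ is trivial if and only if $M_2$ and $M_3$ are both trivial;
\item for $c=2$, we have $\dim M_1=2$ if and only if $\Omega_2=\alpha^2\Omega_3$ on $M$;
\item for $c=3,4,\dots$, we have $\dim M_1=c$.
\end{itemize}
\end{Cor}

The irreducible Fock models of \cite{BC1} have $c=2$, with $M$ equal to their odd part. They correspond to the points $(\Omega_2,\Omega_3)=(\alpha^2,1)$ and $(1,\alpha^{-2})$ of the line $\Omega_2=\alpha^2\Omega_3$, with $M_3$, respectively $M_2$, trivial. Corollary \ref{CorE} recovers the existence of their invariant superhermitian form, the Bessel-Fischer product.

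\end{document}
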